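# On the projection theorem in metric spaces, bi-Lipschitz pieces and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a quantitative Besicovitch–Federer theorem in metric spaces: a $k$-AD-regular metric space is uniformly rectifiable if and only if each of its balls carries a Lipschitz map into $\mathbb R^k$ whose image stays large under all perturbations with small Lipschitz constant. For the proof, we show that P. Jones's bi-Lipschitz decomposition theorem holds for every Lipschitz map on a lower regular space, after an arbitrarily small perturbation in the Lipschitz norm. If the perturbation is measured in the uniform norm, the decomposition holds on every compact metric space of finite Hausdorff measure. This is a quantitative form of a theorem of D. Bate.

## 1. Introduction

The Besicovitch–Federer theorem says that a subset of $\mathbb R^n$ of finite $\mathcal H^k$ measure is purely $k$-unrectifiable exactly when almost all of its projections onto $k$-planes are null [11, §3.3]. One projection may be large by accident, but many large projections can only come from a piece of $\mathbb R^k$ inside the set. A theorem of P. Jones [13] finds such pieces with uniform bounds when the domain is a cube: a Lipschitz map $[0,1]^k\to\mathbb R^k$ is bi-Lipschitz on a bounded number of sets, and the remainder has small image. We ask what survives of these two results when the domain is a metric space.

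The qualitative problem is well understood. D. Bate, M. Csörnyei and B. Wilson showed that the projection theorem fails for linear maps in infinite dimensions [3]. After work of H. Pugh [21], D. Bate replaced linear maps by the space of $1$-Lipschitz maps with the uniform distance. He proved that a purely unrectifiable set of finite measure and positive lower density has null image under the typical such map [2]. D. Bate and J. Weigt removed the density assumption [5]; see also [23]. These proofs rest on Alberti representations and give no bounds.

The quantitative problem belongs to the theory of uniform rectifiability of G. David and S. Semmes [8]. One of its aims is to recognize uniformly rectifiable sets from the Lipschitz functions defined on them. A. Merlo recently achieved this for the affine approximation of Lipschitz functions, by proving the WALA conjecture [19]. For projections, after [9, 17], T. Orponen proved that an AD-regular subset of $\mathbb R^n$ with plenty of big projections has big pieces of Lipschitz graphs [20]; see also [6]. These results are Euclidean. Moreover, by an example of T. Hrycak (see [20]), sets with big pieces of Lipschitz graphs form a proper subclass of the uniformly rectifiable sets. In metric spaces, D. Bate, M. Hyde and R. Schul characterized uniform rectifiability by flatness conditions [4], but we know of no characterization by projections.

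Jones's theorem has been extended to metric targets [22], to certain topological manifolds [10], and to regular domains on which the map satisfies a surjectivity condition at small scales [7]. It is false for general domains. The four-corner Cantor set projects onto an interval, although none of its subsets of positive length is bi-Lipschitz to a subset of the line. See [15, 16] for more on this failure.

### The projection problem and main results

Let $|A|$ denote the Lebesgue outer measure of $A\subseteq\mathbb R^k$. Let $\operatorname{Lip}(X,\mathbb R^k)$ be the Banach space of Lipschitz maps, with norm $|h(x_0)|+\operatorname{Lip}(h)$. In our results, an open set of linear projections is replaced by a ball of this space. We begin with the qualitative statement.

**Theorem 1.1.** *Let $X$ be a complete metric space. Let $S\subseteq X$ be a Borel set with $\mathcal H^k(S)<\infty$ and with positive lower $k$-density at $\mathcal H^k$-almost every point. If $S$ is purely $k$-unrectifiable, then the maps $h$ with $|h(S)|=0$ form a residual subset of $\operatorname{Lip}(X,\mathbb R^k)$. Otherwise they are not dense.*

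For the target $\mathbb R^k$, this improves the approximation in [2, Theorem 1.1] from the uniform norm to the Lipschitz norm.

A metric space is *$k$-AD-regular* if $\mathcal H^k(B(x,r))$ is comparable to $r^k$ for all $x$ and all $0<r<\operatorname{diam}X$. Such a space is *uniformly rectifiable* if there are $\vartheta,L>0$ such that each of these balls contains a set $F$ with $\mathcal H^k(F)\ge\vartheta r^k$ that admits an $L$-bi-Lipschitz map into $\mathbb R^k$. This is equivalent to having big pieces of Lipschitz images; see [4, 22]. The quantitative statement is the following.

**Theorem 1.2.** *A complete $k$-AD-regular metric space $X$ is uniformly rectifiable if and only if there is $\delta>0$ with the following property. For every $x\in X$ and $0<r<\operatorname{diam}X$ there is a $1$-Lipschitz map $g:B(x,r)\to\mathbb R^k$ such that*
$$|(g+u)(B(x,r))|\ge\delta r^k\qquad\text{for every $\delta$-Lipschitz map }u:B(x,r)\to\mathbb R^k.$$

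Both theorems come from a decomposition result which assumes nothing about the map. We say that $h:X\to\mathbb R^k$ has an *$(N,L,\delta)$-decomposition* if there are compact sets $F_1,\dots,F_N\subseteq X$ such that $h$ is $L$-bi-Lipschitz on each $F_i$ and
$$\big|h\big(X\setminus(F_1\cup\dots\cup F_N)\big)\big|\le\delta .$$
A Borel measure $\mu$ on $X$ is *lower regular* if $\mu(B(x,r))\ge r^k$ for all $x\in X$ and $0<r\le1$. Throughout, $C$ and $c$ are positive constants depending only on $k$.

**Theorem 1.3.** *Let $X$ be a compact metric space with $\operatorname{diam}X\le1$ which carries a lower regular measure of mass at most $M$. Let $g:X\to\mathbb R^k$ be $1$-Lipschitz and let $0<\delta<1/2$. Then there is $u:X\to\mathbb R^k$ with $\operatorname{Lip}(u)\le\delta$ and $\|u\|_\infty\le\delta$ such that $g+u$ has an $(N,L,\delta)$-decomposition, where*
$$L\le C(M/\delta)^2,\qquad N\le\exp\big((M/\delta)^C\big).$$

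Thus Jones's theorem, which fails on general domains, is restored by an arbitrarily small perturbation. Lower regularity cannot be dropped; see Example 5.2. It can be dropped if the perturbation is measured as in Bate's theorem.

**Theorem 1.4.** *Let $X$ be a compact metric space with $\operatorname{diam}X\le1$ and $\mathcal H^k(X)\le M$, where $M\ge1$. Let $g:X\to\mathbb R^k$ be $1$-Lipschitz and let $0<\delta<1/2$. Then there is a $1$-Lipschitz map $h:X\to\mathbb R^k$ with $\|h-g\|_\infty\le\delta$ which has an $(N,L,\delta)$-decomposition, where*
$$L\le(M/\delta)^C,\qquad N\le\exp\big((M/\delta)^C\big).$$

So either $g$ is uniformly close to a $1$-Lipschitz map with small image, or $X$ contains a bi-Lipschitz copy of a subset of $\mathbb R^k$ whose size and distortion are controlled by $k$, $M$ and $\delta$ alone. If $X$ is purely unrectifiable, the pieces are null, and we recover the theorem of [2, 5] for the target $\mathbb R^k$ without Alberti representations.

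### Sheets and their edges

The central objects of the paper are the *sheets* of a map $f$ over a dyadic cube $P\subset\mathbb R^k$ of side $\ell$. These are the components, at resolution $\ell$, of the preimage of a fixed multiple of $P$. Their number is bounded by the density of $f_\#\mu$.

If every sheet spreads over all of $P$, then every sheet has a descendant over each subcube. The number of sheets then cannot decrease, so they can split only a bounded number of times. This persistence is the mechanism of G. David's argument in [7], where it is a hypothesis. We produce it by perturbing the map.

If a sheet does not spread over $P$, its image has an edge. By lower regularity its density jumps across the edge, and by the isoperimetric inequality the edge is large. We translate the sheet by a vector of length about $\varepsilon\ell$, with a random sign. This creates jumps in the density of $f_\#\mu$ on a portion of $P$ of order $\varepsilon$. It also changes the derivative of $f$ by a martingale increment, whose variance is of order $\varepsilon^2$. The proof rests on the gap between these two powers of $\varepsilon$.

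### Structure of the proof

We perform these translations scale after scale. A finite measure has a bounded total amount of jumps, so a typical point takes part in $O(1/\varepsilon)$ translations. The accumulated change of the derivative is therefore $O(\sqrt\varepsilon)$ outside a small set, on which we stop perturbing.

As in [19], the difficulty is to act on many scales with a single Lipschitz function. There the accumulated derivatives are cancelled with width functions. Here they perform a random walk, as in constructions by laminates. Near any point, each perturbation is a smooth function of the current map. The walk therefore takes place among $k\times k$ matrices, whatever the geometry of $X$.

For the final map, most points of $\mathbb R^k$ lie in boundedly many cubes over which some sheet has an edge. It follows that the map folds at a bounded number of scales around most points. A colouring argument in the spirit of [13] then gives the pieces.

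To prove Theorem 1.4, we cut the part of $X$ of low density into separated sets and collapse their images one by one.

### Further developments

We do not know whether Theorem 1.1 holds without the density assumption, or whether $N$ can be taken polynomial in $M/\delta$. Our perturbations are nonlinear, so Theorem 1.2 complements Orponen's theorem and does not contain it. It would also be interesting to replace $\mathbb R^k$ by a Carnot group, as in the metric WALA condition proposed in [19]. Sheets cannot be translated freely in that setting.

### Organization of the paper

Section 2 contains three lemmas. Theorem 1.3 is proved in Section 3 and Theorem 1.4 in Section 4. In Section 5 we deduce Theorems 1.1 and 1.2, give an application to normal currents, and present the example.

## 2. Preliminaries

### 2.1. List of frequently used notations

| | |
|---|---|
| $B(x,r)$ | closed ball |
| $\mathcal H^k$ | Hausdorff measure, normalized to be Lebesgue measure on $\mathbb R^k$ |
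| $Q(z,r)$ | the cube $z+[-r,r]^k$ |
| $\mathcal M\nu(z)$ | the maximal function $\sup_{r>0}r^{-k}\nu(Q(z,r))$ |
| $aP$ | the cube concentric with $P$ and $a$ times as large |
| $f_\#\mu$, $\mu\llcorner S$ | push-forward and restriction of $\mu$ |

We use the weak type inequality $|\{\mathcal M\nu>t\}|\le C\nu(\mathbb R^k)/t$. Lipschitz maps into $\mathbb R^k$ are extended coordinatewise by McShane's theorem, preserving the supremum of each coordinate.

In §2.3 and in Section 3, $\mathbb R^k$ carries the maximum norm. Elsewhere it carries the Euclidean norm.

### 2.2. Lower regular measures

**Lemma 2.1.** *Let $\mu$ be a finite Borel measure on a metric space $X$.*

1. *Let $E\subseteq X$ be compact and non-empty, and suppose that $\mu(B(x,r))\ge\gamma r^k$ for $x\in E$ and $0<r\le1$. Then $E$ carries a lower regular measure of mass $3^k\mu(X)/\gamma$.*
2. *If $X$ is compact, $\mu$ is lower regular and $f:X\to\mathbb R^k$ is $2$-Lipschitz, then $|f(F)|\le C\mu(F)$ for every Borel set $F$.*

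*Proof.* Fix a dense sequence in $E$. Let $\pi(y)=y$ on $E$. For $y\notin E$, let $\pi(y)$ be the first term of the sequence within distance $2\operatorname{dist}(y,E)$ of $y$. The map $\pi$ is Borel, and $\pi(B(x,r/3))\subseteq B(x,r)$ for $x\in E$. Hence $3^k\gamma^{-1}\pi_\#\mu$ is lower regular on $E$.

For the second item, let $U\supseteq F$ be open. Choose disjoint balls $B(x_i,r_i)\subseteq U$ with $r_i\le1$ whose fivefold enlargements cover $F$. Then $|f(F)|\le C\sum r_i^k\le C\mu(U)$, and we conclude by outer regularity. ∎

### 2.3. The jumps of a measure

Put
$$\theta(z):=\prod_{i=1}^k(1-|z_i|)_+,\qquad\theta_\rho(z):=\rho^{-k}\theta(z/\rho).$$
The integer translates of $\theta$ form a partition of unity.

**Lemma 2.2.** *Let $\nu$ be a finite measure on $\mathbb R^k$, and let $b>0$ and $H\ge1$. Let $J(\rho)$ be the set of $w\in\mathbb R^k$ for which there is $a\in\mathbb Z^k$ with $|a|\le3$ such that $\nu*\theta_\rho(w)$ and $\nu*\theta_\rho(w+\rho a)$ are both at most $H$ and differ by at least $b$. If $\rho_0,\rho_1,\dots$ are powers of $1/2$ with $\rho_{j+1}\le\rho_j/4$, then*
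$$\sum_j|J(\rho_j)|\le CH^2b^{-2}\nu(\mathbb R^k).$$

*Proof.* Write $F_\rho=\nu*\theta_\rho$. For every positive integer $n$, linear interpolation in each variable gives $\theta(z/n)=\sum_{a\in\mathbb Z^k}\theta(a/n)\theta(z-a)$. Therefore
$$F_{n\rho}(w)=\sum_{a\in\mathbb Z^k}p_aF_\rho(w+\rho a),\qquad p_a:=n^{-k}\theta(a/n),\qquad\sum_ap_a=1 .$$
Let $\Phi(s)=\log(1+s)$ and $I(\rho)=\int\Phi(F_\rho)$. Then $0\le I(\rho)\le\nu(\mathbb R^k)$, and $I(n\rho)\ge I(\rho)$ by Jensen's inequality.

Now take $n=4$, so that $p_a\ge16^{-k}$ for $|a|\le3$. Let $w\in J(\rho)$, and let $s,s'$ be the two values in the definition. Move a weight $16^{-k}$ from each of them to their mean and apply Jensen's inequality. This gives
$$\Phi(F_{4\rho}(w))-\sum_ap_a\Phi(F_\rho(w+\rho a))\ge16^{-k}\Big(2\Phi\big(\tfrac{s+s'}2\big)-\Phi(s)-\Phi(s')\Big)\ge cb^2H^{-2}.$$
The left-hand side is non-negative for every $w$, so $cb^2H^{-2}|J(\rho)|\le I(4\rho)-I(\rho)$. Since $I(4\rho_{j+1})\le I(\rho_j)$, the sum over $j$ telescopes. ∎

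### 2.4. Collapsing sets of small measure

The next lemma is needed only for Theorem 1.4. Maps of this kind underlie the solutions of Laczkovich's problem in the plane [18] and, by A. Gáspár, in all dimensions [12]. We claim no novelty for it. We include a proof, modelled on the transport proof of the isoperimetric inequality, in order to have the exact statement we use.

**Lemma 2.3.** *For every bounded Borel set $A\subset\mathbb R^k$ there is a $1$-Lipschitz map $\Psi:\mathbb R^k\to\mathbb R^k$ with $|\Psi(A)|=0$ and $\|\Psi-\mathrm{id}\|_\infty\le C|A|^{1/k}$.*

*Proof.* Let $\omega$ be the volume of the unit ball and $C_0=3\omega^{-1/k}$. Put $m(\Psi)=\int_A|\det D\Psi|$. Let $\mathcal K$ be the set of $1$-Lipschitz maps with
$$\|\Psi-\mathrm{id}\|_\infty+C_0\,m(\Psi)^{1/k}\le C_0|A|^{1/k}.$$
It contains the identity. Jacobians of $1$-Lipschitz maps are weak\* continuous under locally uniform convergence, so $m$ is lower semicontinuous. Hence $m$ attains its minimum $m_0$ on $\mathcal K$ at some $\Psi$. As $|\Psi(A)|\le m_0$, it suffices to prove that $m_0=0$.

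Suppose that $m_0>0$. Let $n(z)=\#(A\cap\Psi^{-1}(z))$, so that $\int n=m_0$ by the area formula. By the theorems of Y. Brenier and R. McCann [24, Theorems 2.12 and 4.8], there is a convex $1$-Lipschitz function $\phi$ on $\mathbb R^k$ whose gradient transports $n/m_0$ to the uniform probability on the unit ball. Its Aleksandrov Hessian satisfies $\det D^2\phi=\omega n/m_0$ almost everywhere on $\{n>0\}$.

On that set $n\ge1$, so $\operatorname{tr}D^2\phi\ge k(\omega/m_0)^{1/k}$. The distributional Laplacian of $\phi$ dominates this trace. By Fatou's lemma, some mollification $\tilde\phi$ of $\phi$ satisfies
$$\int n\,\Delta\tilde\phi\ge\tfrac12k\,\omega^{1/k}m_0^{1-1/k}.$$
The Hessian of $\tilde\phi$ is bounded and non-negative. For small $t>0$ the map $\Psi_t=(\mathrm{id}-t\nabla\tilde\phi)\circ\Psi$ is therefore $1$-Lipschitz, and $\|\Psi_t-\Psi\|_\infty\le t$. Moreover
$$m(\Psi_t)=\int n\det(\mathrm I-tD^2\tilde\phi)=m_0-t\int n\,\Delta\tilde\phi+O(t^2).$$
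Thus $C_0m(\Psi_t)^{1/k}\le C_0m_0^{1/k}-\frac32t+O(t^2)$. For small $t$ we get $\Psi_t\in\mathcal K$ and $m(\Psi_t)<m_0$, a contradiction. ∎

## 3. Quantitative results

In this section we prove Theorem 1.3. Fix $X$, $M$, $g$ and $\delta$ as in its statement, and let $\mu$ be the lower regular measure. Note that $M\ge1$. We work with the maximum norm and obtain an $(N,L,C\delta)$-decomposition. The theorem follows after replacing $\delta$ by $c\delta$.

Put $\Lambda:=M/\delta>2$. Let $\kappa$ and $\varepsilon$ be the largest powers of $1/2$ with
$$\kappa\le c_1\Lambda^{-1},\qquad\varepsilon\le c_2\,\delta^2\kappa^k\Lambda^{-5},\tag{3.1}$$
where $c_1,c_2$ are sufficiently small constants depending only on $k$. In particular $\varepsilon\le c_2\min(\delta,\kappa)$. Each of $M$, $\delta^{-1}$, $\kappa^{-1}$, $\varepsilon^{-1}$ is at most $\Lambda^C$. For $j\ge0$ set
$$\ell_j:=\kappa^j,\qquad\rho_j:=\varepsilon\ell_j .$$
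Let $\mathcal D_j$ be the family of half-open dyadic cubes of side $\ell_j$ in $\mathbb R^k$. Their dilates $aP$ are also taken half-open.

### 3.1. Sheets

**Definition 3.1.** Let $f:X\to\mathbb R^k$ be $2$-Lipschitz and let $P\in\mathcal D_j$. Two points of $f^{-1}(15P)$ are equivalent if they can be joined by a finite chain in $f^{-1}(15P)$ with steps of length at most $\ell_j$. The equivalence classes are the *sheets* of $f$ over $P$.

- A sheet $S$ is *essential* if $f(S)$ meets $3P$.
- A sheet $S$ is *complete* if $f(S)$ meets every cube of $\mathcal D_{j+1}$ contained in $P$.
- The cube $P$ is *heavy* for $f$ if $15P$ contains a dyadic cube $R$ of side $\rho_j$ with $f_\#\mu(R)>\Lambda|R|$.

Sheets are Borel sets, being relatively open in $f^{-1}(15P)$. Since $f$ is $2$-Lipschitz,
$$x\in S\ \text{ and }\ f(x)\in11P\quad\Longrightarrow\quad B(x,\ell_j)\subseteq S.\tag{3.2}$$

The following lemma locates the edge of an incomplete sheet.

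**Lemma 3.2.** *Suppose that $P\in\mathcal D_j$ is not heavy for $f$, and that $S$ is an essential sheet over $P$ which is not complete. Put $\rho=\rho_j$ and $F_S=f_\#(\mu\llcorner S)*\theta_\rho$. Then there are $a\in\mathbb Z^k$ with $|a|\le3$ and a Borel set $W\subseteq7P$ such that*
$$|W|\ge c\,\varepsilon\kappa^k\Lambda^{-1}|P|,$$
*and such that $F_S(w)=0$ and $F_S(w+\rho a)\ge14^{-k}$ for every $w\in W$.*

*Proof.* Write $\ell=\ell_j$. Define
$$\psi(w):=\min\big\{1,\ \big(\rho^{-1}\operatorname{dist}(w,f(S))-1\big)_+\big\},$$
$$W_0:=\{w\in7P:\rho<\operatorname{dist}(w,f(S))<2\rho\}.$$
Then $|\nabla\psi|\le C\rho^{-1}\mathbf 1_{W_0}$ almost everywhere in $7P$.

The set $f(S)$ misses a cube $P'\subseteq P$ of side $\kappa\ell\ge8\rho$. Hence $\psi=1$ on $\frac12P'$.

Next choose $x\in S$ with $f(x)\in3P$. By (3.2), $B:=B(x,\ell)\subseteq S$, and $f(B)\subseteq7P$. Let $U\subseteq7P$ be the union of the dyadic cubes of side $\rho$ that meet $f(B)$. Then $\psi=0$ on $U$. Since $P$ is not heavy, $\ell^k\le\mu(B)\le\Lambda|U|$.

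The Poincaré inequality on $7P$ now gives
$$\Big(\frac{\kappa\ell}2\Big)^k\frac{\ell^k}\Lambda\le\iint_{7P\times7P}|\psi(w)-\psi(w')|\,dw\,dw'\le C\ell^{k+1}\frac{|W_0|}\rho .$$
That is, $|W_0|\ge c\varepsilon\kappa^k\Lambda^{-1}|P|$.

Let $w\in W_0$. Then $F_S(w)=0$. Choose $y\in S$ with $|f(y)-w|<2\rho$. By (3.2) the ball $B(y,\rho/2)$ lies in $S$, and its image lies in $Q(w,3\rho)$. The translates of $\theta$ form a partition of unity, so
$$\sum_{a\in\mathbb Z^k,\ |a|\le3}F_S(w+\rho a)\ge\rho^{-k}\mu(B(y,\rho/2))\ge2^{-k}.$$
One of these $7^k$ terms is at least $14^{-k}$. The same $a$ works on a subset $W\subseteq W_0$ with $|W|\ge7^{-k}|W_0|$. ∎

### 3.2. The perturbation

For $P\in\mathcal D_j$, fix a smooth function $0\le\chi_P\le1$ which equals $1$ on $9P$ and is supported in $11P$, with $|\nabla\chi_P|\le C/\ell_j$ and $|\nabla^2\chi_P|\le C/\ell_j^2$. Let $\sigma_P=\pm1$, for $P\in\bigcup_j\mathcal D_j$, be independent symmetric random signs. Let $\mathcal F_j$ be the $\sigma$-algebra generated by the signs of the cubes in $\mathcal D_0,\dots,\mathcal D_{j-1}$.

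We construct $\mathcal F_j$-measurable $2$-Lipschitz maps $h_j:X\to\mathbb R^k$ and Borel fields $T_j$ of $k\times k$ matrices on $X$. We start from $h_0=g$ and $T_0=\mathrm I$. Suppose that $h_j$ and $T_j$ are given. Sheets and heaviness of cubes of $\mathcal D_j$ will always refer to $h_j$. A cube $P\in\mathcal D_j$ is called:

- *frozen*, if $\|T_j(x)-\mathrm I\|>\delta/2$ for some $x\in h_j^{-1}(15P)$;
- *defective*, if it is neither frozen nor heavy and some essential sheet over it is not complete;
- *good*, if it is not frozen, heavy or defective.

There are finitely many defective cubes in $\mathcal D_j$. Let $\mathcal S_j$ be a maximal family of them for which the cubes $15P$ are pairwise disjoint. Every defective cube of $\mathcal D_j$ then lies in $29P$ for some $P\in\mathcal S_j$.

For $P\in\mathcal S_j$, choose an essential sheet $S_P$ that is not complete. Let $a_P$ and $W_P$ be given by Lemma 3.2, and put $t_P:=\rho_ja_P$. All these choices depend only on $h_j$ and $T_j$. Define
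$$v_j(x):=\sum_{P\in\mathcal S_j}\sigma_P\mathbf 1_{S_P}(x)\,\chi_P(h_j(x))\,\frac{t_P}2,$$
$$A_j(x):=\sum_{P\in\mathcal S_j}\sigma_P\mathbf 1_{S_P}(x)\,\frac{t_P}2\otimes\nabla\chi_P(h_j(x)),$$
$$h_{j+1}:=h_j+v_j,\qquad T_{j+1}:=(\mathrm I+A_j)T_j .$$
At each point at most one term of each sum is non-zero. Hence $|v_j|\le\frac32\rho_j$ and $\|A_j\|\le C\varepsilon$. The next lemma shows that $h_{j+1}$ is again $2$-Lipschitz, so that the construction continues.

**Lemma 3.3.** *For every choice of the signs and every $j$:*

1. *$\|T_j-\mathrm I\|\le\frac34\delta$ on $X$;*
2. *$\operatorname{Lip}(h_j-g)\le\delta$;*
3. *$\|T_j(x)-T_j(y)\|\le\delta/4$ whenever $d(x,y)\le\ell_j$.*

*Proof.* We argue by induction, assuming the lemma for all indices smaller than $j$.

If $A_{j-1}(x)\ne0$, then $h_{j-1}(x)\in15P$ for a cube $P$ that is not frozen. So $\|T_{j-1}(x)-\mathrm I\|\le\delta/2$, and $\|T_j(x)-\mathrm I\|\le\delta/2+C\varepsilon$. If $A_{j-1}(x)=0$, then $T_j(x)=T_{j-1}(x)$. This proves item 1. In particular, for $i\le j$ the matrices $T_i$ and $T_i^{-1}$ have norm at most $2$.

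Fix $x\ne y$. Write $d=d(x,y)$ and $\Delta_i=h_i(y)-h_i(x)$. Let $i<j$ be such that $d\le\ell_i$. Suppose that $h_i(x)$ or $h_i(y)$ lies in the support of $\chi_P$ for some $P\in\mathcal S_i$. Then both lie in $15P$, so $P$ is unique, and $\mathbf 1_{S_P}(x)=\mathbf 1_{S_P}(y)$ by (3.2). Taylor's formula gives
$$\Delta_{i+1}=(\mathrm I+A_i(x))\Delta_i+e_i,\qquad|e_i|\le C\varepsilon\frac{d^2}{\ell_i},\qquad\|A_i(x)-A_i(y)\|\le C\varepsilon\frac d{\ell_i}.\tag{3.3}$$
If there is no such $P$, then $v_i$ and $A_i$ vanish at $x$ and $y$, and (3.3) is trivial.

Let $n$ be the number of indices $i<j$ with $d\le\ell_i$. Iterating (3.3), we obtain
$$\Delta_n=T_n(x)\Delta_0+\sum_{i<n}T_n(x)T_{i+1}(x)^{-1}e_i .$$
Since $\sum_{i<n}d/\ell_i\le2$, it follows that $|\Delta_n-\Delta_0|\le(\frac34\delta+C\varepsilon)d$. For $n\le i<j$ we have $\ell_i<d$, so
$$|\Delta_j-\Delta_n|\le3\sum_{n\le i<j}\rho_i\le4\varepsilon d.$$
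Item 2 follows if $c_2$ is small.

Finally, if $d\le\ell_j$, then (3.3) holds for all $i<j$. The identity
$$T_j(x)-T_j(y)=\sum_{i<j}T_j(x)T_{i+1}(x)^{-1}\big(A_i(x)-A_i(y)\big)T_i(y)$$
shows that the left-hand side has norm at most $C\varepsilon\le\delta/4$. ∎

The maps $h_j$ converge uniformly to a map $h$, and
$$\operatorname{Lip}(h-g)\le\delta,\qquad\|h-h_j\|_\infty\le2\rho_j .\tag{3.4}$$
In particular $\|h-g\|_\infty\le2\varepsilon\le\delta$. We write $\nu_j=(h_j)_\#\mu$ and $\nu=h_\#\mu$, and we set
$$Y:=\Big\{x\in X:\sup_j\|T_j(x)-\mathrm I\|>\delta/4\Big\}.$$

### 3.3. Packing of the defective cubes

This subsection contains the main estimate.

**Proposition 3.4.** *There is a choice of the signs for which*
$$\sum_{P\text{ defective}}|P|\le\Lambda^C\qquad\text{and}\qquad\mu(Y)\le C\delta .$$

*Proof.* **Step I. Each translation creates jumps.** Fix $P\in\mathcal S_j$. Write $\rho=\rho_j$, $t=t_P$, $S=S_P$ and $b=14^{-k}/4$. For a Borel set $E\subseteq X$, put $F_E=(h_j)_\#(\mu\llcorner E)*\theta_\rho$. Define
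$$F^\pm(w):=F_S(w\mp t/2)+F_{X\setminus S}(w).$$
These two functions are $\mathcal F_j$-measurable.

Let $w'$ be within distance $2\rho$ of $7P$. Only points $x$ with $h_j(x)\in Q(w',3\rho)\subseteq9P$ contribute to $F^\pm(w')$, to $\nu_{j+1}*\theta_\rho(w')$ or to $\nu*\theta_\rho(w')$. At such points $v_j(x)=\sigma_P\mathbf 1_S(x)\,t/2$. Hence
$$\nu_{j+1}*\theta_\rho(w')=F^{\sigma_P}(w').$$
Since $P$ is not heavy, $\nu_j(Q(w',3\rho))\le C\Lambda\rho^k$. Moreover $\|h-h_{j+1}\|_\infty\le2\kappa\rho$ and $\operatorname{Lip}(\theta_\rho)\le C\rho^{-k-1}$. If $c_1$ is small, we conclude that
$$\nu*\theta_\rho(w')\le C\Lambda,\qquad|\nu*\theta_\rho(w')-F^{\sigma_P}(w')|\le C\kappa\Lambda\le b/2.\tag{3.5}$$

Let $D^\pm(w)=F^\pm(w-t/2)-F^\pm(w+t/2)$. For $w\in W_P$, Lemma 3.2 gives
$$D^+(w)-D^-(w)=F_S(w-t)-2F_S(w)+F_S(w+t)\ge4b .$$
So the $\mathcal F_j$-measurable sets $W_P^\pm:=\{w\in W_P:|D^\pm(w)|\ge2b\}$ cover $W_P$. Applying (3.5) at $w'=w\pm t/2$, we find that
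$$W_P^{\sigma_P}-t/2\subseteq J(\rho_j)\cap9P,$$
where $J(\rho_j)$ is the set of Lemma 2.2 for the measure $\nu$ and $H=C\Lambda$.

**Step II. The expected number of translations.** The cubes $9P$ with $P\in\mathcal S_j$ are disjoint. By Lemma 2.2, for every choice of the signs,
$$\sum_j\sum_{P\in\mathcal S_j}|W_P^{\sigma_P}|\le C\Lambda^2M .$$
The sign $\sigma_P$ is independent of $\mathcal F_j$. So the conditional expectation of $|W_P^{\sigma_P}|$ given $\mathcal F_j$ is at least $|W_P|/2$. By Lemma 3.2,
$$\mathbb E\sum_j\sum_{P\in\mathcal S_j}|P|\le C\Lambda^3\kappa^{-k}M\,\varepsilon^{-1}.\tag{3.6}$$

**Step III. The size of the martingale.** For fixed $x$ we have $\mathbb E[A_j(x)\mid\mathcal F_j]=0$, so $T_j(x)$ is a martingale. Its $j$-th increment has norm at most $C\varepsilon$. It vanishes unless $h_j(x)\in15P$ for some $P\in\mathcal S_j$. The orthogonality of the increments in the Hilbert–Schmidt norm and Doob's inequality give
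$$\mathbb P(x\in Y)\le C\delta^{-2}\varepsilon^2\;\mathbb E\sum_j\sum_{P\in\mathcal S_j}\mathbf 1_{15P}(h_j(x)).$$
We integrate in $x$ and use that $\nu_j(15P)\le15^k\Lambda|P|$ for $P\in\mathcal S_j$. By (3.6) and (3.1),
$$\mathbb E\,\mu(Y)\le C\delta^{-2}\Lambda^4\kappa^{-k}M\,\varepsilon\le CM/\Lambda=C\delta .\tag{3.7}$$

By Markov's inequality, for some choice of the signs both random variables in (3.6) and (3.7) are at most three times these bounds. The total measure of the defective cubes of $\mathcal D_j$ is at most $29^k\sum_{P\in\mathcal S_j}|P|$, and the proposition follows. ∎

From now on the signs are fixed as in Proposition 3.4.

### 3.4. The exceptional set

For $z\in\mathbb R^k$, let $P_j(z)$ be the cube of $\mathcal D_j$ that contains $z$.

**Proposition 3.5.** *There is a Borel set $Z\subseteq\mathbb R^k$ with $|\mathbb R^k\setminus Z|\le C\delta$ such that, for every $z\in Z$:*

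1. *$\nu(Q(z,r))\le\Lambda r^k$ for all $r>0$;*
2. *$P_j(z)$ is good for all but at most $\Lambda^C$ values of $j$.*

*Proof.* The set $O=\{\mathcal M\nu>3^{-k}\Lambda\}$ is open, and $|O|\le CM/\Lambda=C\delta$. Item 1 holds outside $O$.

*Frozen cubes.* Let $z\in P$, where $P\in\mathcal D_j$ is frozen. Choose $x\in h_j^{-1}(15P)$ with $\|T_j(x)-\mathrm I\|>\delta/2$. By item 3 of Lemma 3.3, $B(x,\ell_j)\subseteq Y$. By (3.4), $h$ maps this ball into $Q(z,11\ell_j)$. Thus $\mathcal M(h_\#(\mu\llcorner Y))(z)\ge11^{-k}$. The union of all frozen cubes therefore has measure at most $C\mu(Y)\le C\delta$.

*Heavy cubes.* Let $P\in\mathcal D_j$ be heavy and not contained in $O$. Let $R\subseteq15P$ be a dyadic cube of side $\rho_j$ with $\nu_j(R)>\Lambda|R|$. For $w\in R$, (3.4) gives $\nu(Q(w,3\rho_j))\ge\nu_j(R)$. Hence $R\subseteq O$, and
$$\tfrac12R\subseteq O_j:=\{w:\rho_j/4\le\operatorname{dist}(w,\mathbb R^k\setminus O)\le8\ell_j\}.$$
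The cubes $15P$ with $P\in\mathcal D_j$ have bounded overlap. So the total measure of such cubes $P\in\mathcal D_j$ is at most $C\varepsilon^{-k}|O_j|$. Each point of $O$ belongs to at most $C\log(1/\varepsilon)$ of the sets $O_j$. Summing over $j$, the measures of the heavy cubes not contained in $O$ add up to at most $\Lambda^C$.

The measures of the defective cubes also add up to at most $\Lambda^C$. By Chebyshev's inequality, the points lying in more than $\Lambda^C/\delta$ cubes of these two kinds form a set of measure at most $C\delta$. We obtain $Z$ by removing from $\mathbb R^k$ this set, the set $O$ and the frozen cubes. ∎

### 3.5. Counting the folds

We say that $j\ge0$ is a *folding level* of $x\in X$ if there is $y\in X$ with
$$\ell_{j+1}<d(x,y)\le\ell_j\qquad\text{and}\qquad|h(x)-h(y)|<\tfrac12\kappa^2d(x,y).\tag{3.8}$$

**Proposition 3.6.** *If $h(x)\in Z$, then $x$ has at most $\Lambda^C$ folding levels.*

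*Proof.* Put $z=h(x)$ and $P_j=P_j(z)$. Let $n_j$ be the number of essential sheets over $P_j$.

**Step I. Sheets are few and small.** By (3.4) and Proposition 3.5,
$$\mu(h_j^{-1}(19P_j))\le\nu(Q(z,11\ell_j))\le C\Lambda\ell_j^k .\tag{3.9}$$
Each essential sheet contains a ball of radius $\ell_j$, by (3.2). Hence $n_j\le C\Lambda$.

Suppose that a sheet over $P_j$ contains two points $p,q$ with $d(p,q)\ge4m\ell_j$, where $m\in\mathbb N$. For each $i=0,\dots,m$, a chain from $p$ to $q$ contains a point whose distance from $p$ lies in $[4i\ell_j,(4i+1)\ell_j)$. The balls of radius $\ell_j$ around these points are disjoint and lie in $h_j^{-1}(19P_j)$. So $m+1\le C\Lambda$ by (3.9). If $c_1$ is small, every sheet over $P_j$ therefore has diameter at most
$$C\Lambda\ell_j\le\kappa^{-1}\ell_j .\tag{3.10}$$

**Step II. Sheets persist over good cubes.** Since $|v_j|\le\frac32\rho_j$ and $\kappa,\varepsilon$ are small, we have $h_{j+1}^{-1}(15P_{j+1})\subseteq h_j^{-1}(3P_j)$. Thus every sheet over $P_{j+1}$ is contained in an essential sheet over $P_j$. Call $j$ a *branching level* if some sheet over $P_j$ contains two essential sheets over $P_{j+1}$.

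Suppose that $P_j$ is good, and let $S$ be an essential sheet over it. Then $S$ is complete, so it contains a point $y$ with $h_j(y)\in P_{j+1}$. As $\frac32\rho_j<\ell_{j+1}$, we have $h_{j+1}(y)\in3P_{j+1}$. So $S$ contains an essential sheet over $P_{j+1}$.

It follows that $n_{j+1}\ge n_j$ whenever $P_j$ is good, with strict inequality if $j$ is also a branching level. We have $0\le n_j\le C\Lambda$, and $P_j$ is good with at most $\Lambda^C$ exceptions. Hence there are at most $\Lambda^C$ branching levels, after increasing $C$.

**Step III. Folds force branching.** Let $y$ and $j$ satisfy (3.8). Then $|h(y)-z|<\ell_{j+2}/2$. By (3.4), both $h_i(x)$ and $h_i(y)$ lie in $3P_i$ for all $i\le j+2$. So $x$ and $y$ belong to essential sheets over each of these cubes.

Over $P_j$ they belong to the same sheet, since $d(x,y)\le\ell_j$. Over $P_{j+2}$ they belong to different sheets, by (3.10) and since $d(x,y)>\ell_{j+1}$. Hence $j$ or $j+1$ is a branching level, and Step II concludes the proof. ∎

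### 3.6. Proof of Theorem 1.3

Let $G=h^{-1}(Z)$. For each $j$, choose a maximal set $\mathcal N_j\subseteq X$ with mutual distances larger than $\ell_{j+1}/2$. Let $p_j:X\to\mathcal N_j$ be a Borel map with $d(x,p_j(x))\le\ell_{j+1}/2$.

For $x\in G$ we have $\mu(B(x,3\ell_j))\le\nu(Q(h(x),6\ell_j))\le C\Lambda\ell_j^k$. The balls of radius $\ell_{j+1}/4$ centred on $\mathcal N_j$ are disjoint. By lower regularity, $B(x,2\ell_j)$ contains at most $C\Lambda\kappa^{-k}\le\Lambda^C$ points of $\mathcal N_j$.

Give each pair $(j,p)$ with $p\in\mathcal N_j$ an independent label, uniformly distributed in $[0,1]$. Say that $x\in G$ is *retained* if, for every folding level $j$ of $x$, the label of $(j,p_j(x))$ is larger than the label of $(j,p)$ for every other $p\in\mathcal N_j\cap B(x,2\ell_j)$. The set of points having $j$ as a folding level is $\sigma$-compact, so this condition is jointly measurable in $x$ and in the labels. By Proposition 3.6, each $x\in G$ is retained with probability at least
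$$q:=(\Lambda^{-C})^{\Lambda^C}.$$

Two retained points $x,y$ cannot satisfy (3.8). If they did, $j$ would be a folding level of both. The points $p_j(x)$ and $p_j(y)$ would be distinct and would lie in $B(x,2\ell_j)\cap B(y,2\ell_j)$, so each would have a larger label than the other. Since $\operatorname{diam}X\le1=\ell_0$, it follows that
$$\tfrac12\kappa^2d(x,y)\le|h(x)-h(y)|\le2d(x,y)$$
on the set of retained points, and hence on its closure.

Repeat the experiment independently $N=\lceil q^{-1}\log\Lambda\rceil$ times. The expected $\mu$-measure of the set of points of $G$ that are never retained is at most $M(1-q)^N\le\delta$. Fix an outcome for which this measure is at most $\delta$, and let $F_1,\dots,F_N$ be the closures of the retained sets. By Proposition 3.5 and Lemma 2.1,
$$\Big|h\Big(X\setminus\bigcup_iF_i\Big)\Big|\le|\mathbb R^k\setminus Z|+C\mu\Big(G\setminus\bigcup_iF_i\Big)\le C\delta .$$
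Finally, $2\kappa^{-2}\le C\Lambda^2$ and $N\le\exp(\Lambda^C)$. By (3.4), the map $u=h-g$ has the required properties. ∎

## 4. Spaces of finite measure

In this section we prove Theorem 1.4. The cutting in Step II is the usual region growing argument, carried out from large scales to small ones.

*Proof of Theorem 1.4.* Let $\mu=\mathcal H^k$ on $X$. After a translation we may assume that $\|g\|_\infty\le1$. Put
$$\tau:=c_3\delta/M,\qquad\gamma:=(c_3\tau\delta)^k,$$
where $c_3$ is a small constant depending only on $k$.

**Step I. The regular part.** The set
$$E:=\{x\in X:\mu(B(x,r))\ge\gamma r^k\text{ for all }0<r\le1\}$$
is compact. If it is empty, take $u=0$ below. Otherwise, by Lemma 2.1 it carries a lower regular measure of mass at most $(M/\delta)^C$.

Apply Theorem 1.3 on $E$ to the map $(1-\delta/2)g$, with parameter $\delta/(4\sqrt k)$. Extend the resulting perturbation $u$ to $X$, so that $\operatorname{Lip}(u)\le\delta/4$ and $\|u\|_\infty\le\delta/4$. The map $f:=(1-\delta/2)g+u$ satisfies
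$$\operatorname{Lip}(f)\le1-\delta/4,\qquad\|f-g\|_\infty\le\tfrac34\delta .$$
Its restriction to $E$ has an $(N,L,\delta/4)$-decomposition $F_1,\dots,F_N$, with $N$ and $L$ as in the statement.

**Step II. Cutting the part of low density.** Let $r_n=(1+\tau)^{-n}$. We shrink a Borel set $V$, initially equal to $X$, in stages $n=0,1,\dots$. At stage $n$, as long as there is $x\in V$ with
$$\mu(V\cap B(x,r_n))\le\min\big\{2^k\gamma r_n^k,\ (1+\tau)^{k+1}\mu(V\cap B(x,r_{n+1}))\big\},\tag{4.1}$$
we declare $K=V\cap B(x,r_{n+1})$ a *core* of stage $n$ and remove $B(x,r_n)$ from $V$. Each stage ends after finitely many steps, by compactness. Let $V_n$ be the set left after stage $n$, and let $V_\infty=\bigcap_nV_n$.

The cores are disjoint. By (4.1), the set $R$ of removed points that lie in no core satisfies
$$\mu(R)\le\big((1+\tau)^{k+1}-1\big)M\le\delta/4 .\tag{4.2}$$

We claim that $\mu(V_\infty\setminus E)=0$. Let $x\in V_\infty\setminus E$, and put $m_n=r_n^{-k}\mu(V_n\cap B(x,r_n))$. Since $x\notin E$, we have $m_n\le2^k\gamma$ for some $n$. Condition (4.1) fails for $x$ and $V_n$, so for every such $n$
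$$\mu(V_n\cap B(x,r_{n+1}))<(1+\tau)^{-k-1}\mu(V_n\cap B(x,r_n)).$$
Hence $m_{n+1}\le m_n/(1+\tau)$. By induction $m_n\to0$, so the upper $k$-density of $V_\infty$ at $x$ is zero. In any metric space, a set of finite $\mathcal H^k$ measure has positive upper $k$-density at almost all of its points [11, 2.10.19]. This proves the claim.

**Step III. Collapsing the cores.** For a core $K$ of stage $n$, put
$$s_K:=\tau r_{n+1}/3,\qquad\phi_K:=\big(1-\operatorname{dist}(\cdot,K)/s_K\big)_+ .$$
All later cores, and the set $V_\infty$, are at distance at least $r_n-r_{n+1}=3s_K$ from $K$. Also $s_{K'}\le s_K$ for every later core $K'$. So the sets $\{\phi_K>0\}$ are pairwise disjoint and do not meet $V_\infty$.

We have $|f(K)|\le\mu(K)\le2^k\gamma r_n^k$. Apply Lemma 2.3 to a bounded Borel set of the same measure containing $f(K)$. We obtain a $1$-Lipschitz map $\Psi_K$ with
$$|\Psi_K(f(K))|=0,\qquad\|\Psi_K-\mathrm{id}\|_\infty\le C\gamma^{1/k}r_n\le\tfrac\delta8s_K,$$
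provided $c_3$ is small. Define
$$h:=f+\sum_K\phi_K\,(\Psi_K\circ f-f).$$
Then $\|h-f\|_\infty\le\delta/8$, so $\|h-g\|_\infty\le\delta$.

Let us check that $h$ is $1$-Lipschitz. Take $x,y\in X$, and suppose first that all cutoffs, except possibly one $\phi=\phi_K$, vanish at both points. With $\Psi=\Psi_K$,
$$\begin{aligned}h(x)-h(y)={}&\phi(x)\big[\Psi(f(x))-\Psi(f(y))\big]+(1-\phi(x))\big[f(x)-f(y)\big]\\&+(\phi(x)-\phi(y))\big[\Psi(f(y))-f(y)\big].\end{aligned}$$
This has norm at most $(1-\delta/4+\delta/8)\,d(x,y)$.

In the remaining case, $\phi_K(x)>0$ and $\phi_{K'}(y)>0$ for two different cores. Then $\phi_K(y)=0$, so $\phi_K(x)\le d(x,y)/s_K$, and $|h(x)-f(x)|\le\frac\delta8d(x,y)$. The same bound holds at $y$. Hence $|h(x)-h(y)|\le d(x,y)$.

**Step IV. Conclusion.** Since $h=f$ on $V_\infty$, the map $h$ is $L$-bi-Lipschitz on the closure of each set $F_i\cap V_\infty$. Every point outside these closures lies in one of four sets:

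- the union of the cores, whose image is null;
- the set $R$, whose image has measure at most $\delta/4$ by (4.2);
- the set $V_\infty\setminus E$, whose image is null by Step II;
- the set $(V_\infty\cap E)\setminus\bigcup_iF_i$, whose image has measure at most $\delta/4$ by Step I.

So $h$ has an $(N,L,\delta)$-decomposition. ∎

## 5. Consequences

### 5.1. The projection theorems

The converse implications rest on one observation. Let $F\subseteq X$, let $\varphi:F\to\mathbb R^k$ be $L$-bi-Lipschitz, and extend $\varphi$ to a $\sqrt kL$-Lipschitz map on $X$. If $\operatorname{Lip}(u)\le1/(2L)$, then $(\varphi+u)|_F$ has a $2L$-Lipschitz inverse. Therefore
$$|(\varphi+u)(F)|\ge(2L)^{-k}\mathcal H^k(F).\tag{5.1}$$

*Proof of Theorem 1.2.* If $X$ is uniformly rectifiable, apply (5.1) to a big piece in $B(x,r)$ and take $g=\varphi/(\sqrt kL)$.

Conversely, assume the condition in the statement, with $\delta<1$. Fix a ball $B=B(x,r)$ and rescale so that $r=1/2$. The ball is compact. Apply Lemma 2.1 to $E=B$ and $\mu=\mathcal H^k\llcorner B(x,3/2)$. It shows that $B$ carries a lower regular measure whose mass is bounded in terms of $k$ and the AD-regularity constant.

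Apply Theorem 1.3 to the map $g$ given by the hypothesis, with parameter $2^{-k-1}\delta$. Since $|(g+u)(B)|\ge2^{-k}\delta$, one of the $N$ pieces $F$ satisfies $|(g+u)(F)|\ge2^{-k-1}\delta/N$. Hence
$$\mathcal H^k(F)\ge2^{-k-1}\delta/(NL^k),$$
and $F$ is $L$-bi-Lipschitz to a subset of $\mathbb R^k$. The constants $N$ and $L$ do not depend on $B$. ∎

*Proof of Theorem 1.1.* Suppose that $S$ is purely unrectifiable. The measure $\mu=\mathcal H^k\llcorner S$ is finite and Radon. By the density assumption, $S$ is the union of a null set and of compact sets $E_n$ with $\operatorname{diam}E_n\le1$, such that $\mu(B(x,r))\ge\gamma_nr^k$ for $x\in E_n$ and $0<r\le1$, with $\gamma_n>0$. Consider the sets
$$U_{n,m}:=\{h\in\operatorname{Lip}(X,\mathbb R^k):|h(E_n)|<1/m\}.$$
Each is open, because $h(E_n)$ is compact and convergence in norm implies uniform convergence on $E_n$.

Each is also dense. Given a Lipschitz map, rescale it to be $1$-Lipschitz and apply Lemma 2.1 and Theorem 1.3 on $E_n$ with a small $\delta$. The pieces are subsets of $S$ that are bi-Lipschitz to subsets of $\mathbb R^k$, so they are null. The perturbed map therefore sends $E_n$ to a set of measure at most $\delta$, and the perturbation extends to $X$ with norm at most $C\delta$.

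Every $h\in\bigcap_{n,m}U_{n,m}$ satisfies $|h(S)|=0$, so such maps form a residual set.

If $S$ is not purely unrectifiable, it contains a set of positive measure that is bi-Lipschitz to a subset of $\mathbb R^k$, by [14, Lemma 4]. By (5.1), there is then a ball of maps $h$ with $|h(S)|>0$. ∎

### 5.2. Normal currents

L. Ambrosio and B. Kirchheim proved that a normal $k$-current concentrated on a set of finite $\mathcal H^k$ measure is rectifiable [1, §8]. Theorem 1.4 gives a quantitative counterpart.

**Corollary 5.1.** *Let $X$ and $M$ be as in Theorem 1.4. Let $T$ be a normal $k$-current on $X$ with $\mathbf M(T)+\mathbf M(\partial T)\le1$. Suppose that $T(\varphi,g_1,\dots,g_k)\ge\vartheta>0$ for some $1$-Lipschitz maps $\varphi:X\to[-1,1]$ and $g:X\to\mathbb R^k$. Then $X$ contains a compact set $F$ with*
$$\mathcal H^k(F)\ge\exp\big(-(2M/\vartheta)^C\big)$$
*that admits a $(2M/\vartheta)^C$-bi-Lipschitz map into $\mathbb R^k$.*

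*Proof.* Note that $\vartheta\le1$. Let $h$ be given by Theorem 1.4, with $\delta<\vartheta/(2k)$. By the equicontinuity of normal currents [1, Proposition 5.1],
$$T(\varphi,h_1,\dots,h_k)\ge\vartheta-k\delta\ge\vartheta/2.$$
The current $h_\#(T\llcorner\varphi)$ is a normal $k$-current in $\mathbb R^k$ whose boundary has mass at most $1$. By [1, Theorem 3.7], it is represented by a function $\beta\in BV(\mathbb R^k)$ with $|D\beta|(\mathbb R^k)\le1$. This function is supported in $h(X)$. The Hölder and Sobolev inequalities give
$$\vartheta/2\le\int\beta\le C|h(X)|^{1/k}.$$
If $\delta=c\vartheta^k$ with $c$ small, then $|h(X)|\ge2\delta$. So one of the $N$ pieces has measure at least $\delta/N$. ∎

### 5.3. The role of lower regularity

**Example 5.2.** In Theorem 1.3, the lower regular measure cannot be replaced by a bound on $\mathcal H^k(X)$. Let $k=1$ and $n\ge2$. For $j=1,\dots,n$ put
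$$E_j:=\bigcup_{i=0}^{n^j-1}\big[in^{-j},\ in^{-j}+n^{-j-1}\big].$$
Let $X$ be the disjoint union of these sets. We use the usual distance within each $E_j$, and distance $1$ between points of different $E_j$. Then $\mathcal H^1(X)=1$. Let $g:X\to[0,1]$ be the natural map, which is $1$-Lipschitz.

Let $\operatorname{Lip}(u)\le1/2$. The restriction of $g+u$ to $E_j$ extends to an increasing map $f_j$ of $\mathbb R$ with slopes in $[\frac12,\frac32]$. So $A_j=f_j(E_j)$ has measure between $1/(2n)$ and $3/(2n)$.

Let $i<j$. The set $A_i$ is a union of $n^i$ intervals $I$, and each $f_j^{-1}(I)$ is an interval of length at most $3n^{-i-1}$. Such an interval meets $E_j$ in measure at most $4n^{-i-2}$. Hence $|A_i\cap A_j|\le6/n^2$. By the Cauchy–Schwarz inequality,
$$|(g+u)(X)|\ge\frac{\big(\sum_j|A_j|\big)^2}{\sum_{i,j}|A_i\cap A_j|}\ge\frac{1/4}{3/2+6}=\frac1{30}.$$

On the other hand, a subset of $X$ with an $L$-bi-Lipschitz map into $\mathbb R$ meets at most $L^2+1$ of the sets $E_j$. Its length is thus at most $(L^2+1)/n$. For fixed $N$ and $L$ and for $n$ large, no such map $g+u$ has an $(N,L,1/60)$-decomposition.
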